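\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\freeprod}{\mathop{\ast}\nolimits}
\DeclareMathOperator{\supp}{supp}

\title[Orbit equivalence to mixing actions]{Free ergodic actions of free
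groups are orbit equivalent to mixing actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every free ergodic probability-measure-preserving action of a
free group has the same orbits as a free action that is mixing of all orders.
The strongest mixing property previously known to occur in every such orbit
equivalence class was total weak mixing. The proof fixes an ergodic
hyperfinite part of a treeing and twists the remaining edges along it by
pseudorandom coordinate flips. The theorem holds for all free products of
infinite amenable groups. For these groups we also show that the mixing
actions in any one free ergodic orbit equivalence class are weakly dense in
the space of all actions.
\end{abstract}

\maketitle

\section{Introduction and main results}

All groups in this paper are countable, and $(X,\mu)$ is a standard nonatomic
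probability space. Actions and countable Borel equivalence relations (CBERs)
are probability-measure-preserving (p.m.p.), and null sets are neglected. Two
actions are \emph{orbit equivalent} if their orbit relations are isomorphic.

By Dye's theorem \cite{Dye}, every ergodic action of $\Z$ has the same orbits
as a mixing action. Ornstein and Weiss \cite{OW} extended this to infinite
amenable groups. The reason in both cases is that there is only one orbit
equivalence class of free ergodic actions. For other groups the conclusion can
fail. For example, Furman's rigidity theorem \cite{Furman} implies that the
action of $\mathrm{SL}_3(\Z)$ on the $3$-torus is not orbit equivalent to a
free mixing action. A nonabelian free group has uncountably many orbit
equivalence classes of free ergodic actions \cite{GP}, and the problem
considered here is whether each of them contains a mixing action.

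A sequence of results points in this direction. Hjorth \cite{Hjorth} proved
that an ergodic treeable relation of cost $r\in\{2,3,\ldots,\infty\}$ is
generated by a free action of $\F_r$. Miller and Tserunyan \cite{MT} showed
that each of the $r$ generators can be made ergodic. Recently Wr\'obel
\cite{Wrobel} showed that the action can be made \emph{totally weak mixing},
meaning that every nontrivial element is weakly mixing. These results leave
the case of mixing open. Total weak mixing is a conjunction of countably many
$G_\delta$ conditions, one for each group element, whereas mixing asks for one
estimate valid for all but finitely many elements. Our first theorem settles
the problem.

\begin{theorem}\label{thm:free}
Let $2\leq r\leq\infty$. Every free ergodic p.m.p. action of $\F_r$ has the
same orbits as a free action of $\F_r$ that is mixing of all orders.
\end{theorem}

A mixing action of a torsion-free group is totally weak mixing, so this
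contains Wr\'obel's theorem. It also shows that, for free ergodic actions of
$\F_r$, mixing imposes no restriction on the orbit relation or on the crossed
product $L^\infty(X)\rtimes\F_r$. For instance, every free ergodic profinite
action of $\F_r$ is orbit equivalent to a mixing action.

The starting point of the proof is the method by which Dai \cite{Dai} showed
that ergodic treeable relations are richly ergodic. That method uses
compression and the Miller--Tserunyan decomposition to hold an ergodic
hyperfinite base fixed, while other edges of a treeing are kept in reserve and
later supply new ergodic transformations. The same paper makes an action
ergodic by twisting a free generator with finite coordinate flips. We twist
the reserved edges by coordinate flips that belong to the base. Because the
base never moves, we can do this infinitely often, on a schedule fixed in
advance, and still generate the whole relation.

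Two further ingredients give mixing. We first add genuine random noise to the
reserved edges, and prove that the resulting random field mixes at a rate that
depends on the noise but not on the action. We then show that part of the
noise can be replaced by a deterministic twist, with almost no effect on any
given finite set of correlations. By the first fact, the effect on \emph{all}
correlations of bounded order is then small. Removing the noise step by step
leaves a mixing action. The use of randomness to construct mixing systems goes
back to Ornstein \cite{Ornstein}, and uniform convergence of correlations is
the basis of Tikhonov's metric on mixing transformations \cite{Tikhonov}. Our
passage from random to Borel labels is the second moment argument of Ab\'ert
and Weiss \cite{AW}.

Orbit equivalence classes of free group actions are also known to be large in
a topological sense. Bowen \cite{Bowen} proved that the class of any free
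action is weakly dense in the space $A(\F_r,X,\mu)$ of all actions. Moriyama
\cite{Moriyama} extended this to free products of infinite abelian groups. For
ergodic classes, our second theorem allows arbitrary infinite amenable factors
and gives density of the mixing actions alone.

\begin{theorem}\label{thm:main}
Let $r\in\{2,3,\ldots,\infty\}$, let $\Gamma$ be a free product of $r$
infinite amenable groups, and let $E$ be an ergodic treeable p.m.p. CBER of
cost $r$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $E$ is the orbit relation of a free action of $\Gamma$ that is mixing of
all orders.
\item The free actions of $\Gamma$ that are mixing of all orders and have
orbit relation isomorphic to $E$ are weakly dense in $A(\Gamma,X,\mu)$.
\end{enumerate}
\end{theorem}

Every free action of such a group $\Gamma$ is treeable of cost $r$
\cite{OW,Gaboriau}. Hence Theorem~\ref{thm:main} applies to all its free
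ergodic actions, and Theorem~\ref{thm:free} is the case in which all factors
are $\Z$.

Section~2 fixes notation and states the known results that we use. Section~3
constructs the base and defines the twists. Section~4 introduces the noise and
proves the two facts described above. Part~(i) of Theorem~\ref{thm:main} is
proved in Section~5, and part~(ii) in Section~6.

\section{Preliminaries}

\subsection{Actions and mixing}

The full group $[E]$ of a p.m.p. CBER is complete for the bi-invariant metric
$d_u(S,T)=\mu\{x:Sx\neq Tx\}$. If $E$ is ergodic, any two countable Borel
partitions whose pieces have matching measures are carried to one another by
an element of $[E]$. The weak topology on $A(\Gamma,X,\mu)$ is the topology of
pointwise convergence of homomorphisms
$\Gamma\to\operatorname{Aut}(X,\mu)$, where the target has its weak topology.
See \cite{Kechris,KM} for these notions. We write $E_\alpha$ for the orbit
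relation of an action $\alpha$.

A \emph{pattern of size $m$} is a list $c=((g_1,A_1),\ldots,(g_m,A_m))$ with
$g_a\in\Gamma$ and $A_a\subseteq X$ Borel. Put
\[
 \Phi_\alpha(c)=\mu\{x:\alpha(g_a)x\in A_a\text{ for all }a\}.
\]

\begin{definition}
The action $\alpha$ is \emph{mixing of all orders} if for all Borel sets
$A_1,\ldots,A_m$ and all $\eps>0$ there is a finite $K\subseteq\Gamma$ such
that
\[
 \Bigl|\Phi_\alpha(c)-\prod_a\mu(A_a)\Bigr|<\eps
 \qquad\text{whenever } g_ag_b^{-1}\notin K\text{ for all }a\neq b.
\]
\end{definition}

Let $V=\bigoplus_{\N}\Z/2\Z$, and let $V_N$ be the subgroup supported on the
first $N$ coordinates.

\begin{theorem}[Dye \cite{Dye}, Ornstein--Weiss \cite{OW}]\label{thm:dye}
Every p.m.p. action of an amenable group has a hyperfinite orbit relation. Any
two ergodic hyperfinite p.m.p. CBERs on nonatomic probability spaces are
isomorphic.
\end{theorem}

In particular, every ergodic hyperfinite relation is generated by a free
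action of $V$, namely a copy of the action on $\{0,1\}^{\N}$ by coordinate
flips. The next result is used only in Section~6.

\begin{theorem}[Foreman--Weiss \cite{FW}; see also
{\cite[Section~13]{Kechris}}]\label{thm:conjugacy}
If $\Lambda$ is an infinite amenable group, the conjugates of any free ergodic
action of $\Lambda$ are weakly dense in $A(\Lambda,X,\mu)$.
\end{theorem}

\subsection{Free products and cost}

A relation $E$ is the \emph{free product} $\freeprod_jR_j$ of subrelations
$R_j$ if they generate $E$ and there is no sequence $x_0,\ldots,x_m=x_0$,
$m\geq1$, with $x_{l-1}\neq x_l$, $x_{l-1}\,R_{j_l}\,x_l$, and consecutive
indices $j_l$ distinct. Free products are associative. A relation on a subset
of $X$ is extended to $X$ by equality, and we write
$\theta(R)=(\theta\times\theta)(R)$.

\begin{lemma}\label{lem:freeprod}
The following hold for arbitrary equivalence relations on a set.
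\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item If $F\subseteq R$ and $A$ is a transversal for $F$, then
$R=F*(R\res A)$.
\item If $E=P*Q$ and $\theta$ is a bijection that maps each $P$-class onto
itself, then $E=P*\theta(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(a) holds because each point is $F$-equivalent to exactly one point of
$A$. For (b), apply $\theta$ to the decomposition and note that $\theta(E)=E$
and $\theta(P)=P$.
\end{proof}

A \emph{treeing} of $E$ is an acyclic Borel graph whose components are the
$E$-classes. By \cite[Th\'eor\`eme~IV.1]{Gaboriau}, the cost $C(E)$ of a
treeable relation is half the mean degree of any treeing. If $E$ is ergodic
and treeable and $\mu(A)>0$, then $E\res A$ is treeable
\cite[Proposition~3.3]{JKL}. Its cost for the normalized measure is
\begin{equation}\label{eq:compression}
 1+\frac{C(E)-1}{\mu(A)}
\end{equation}
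by \cite[Proposition~II.6]{Gaboriau}.

\begin{theorem}[Miller--Tserunyan \cite{MT}]\label{thm:MT}
An ergodic treeable p.m.p. CBER of cost $r\in\{1,2,\ldots,\infty\}$ is a free
product of $r$ ergodic hyperfinite subrelations.
\end{theorem}

Indeed, \cite[Theorem~6.14]{MT}, applied to a treeing, gives a free product of
ergodic hyperfinite relations and at most one finite relation. The former have
cost $1$ and the latter has cost less than $1$, so it is trivial here.

\section{The base and the twists}

From now on $E$ and $\Gamma=\freeprod_{i\in I}\Gamma_i$ are as in
Theorem~\ref{thm:main}, with $I=\{1,\ldots,r\}$ or $I=\{1,2,\ldots\}$. We
write $|g|$ for the number of syllables in the reduced form of $g\in\Gamma$.

\subsection{Tiles and types}\label{sec:tiles}

Let $\Gamma_i\curvearrowright(Y_i,\nu_i)$ be a Bernoulli shift with nonatomic
base, with the convention $(\gamma y)(h)=y(h\gamma)$. Let $R_i$ be its orbit
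relation. A \emph{pairing} is a fixed-point-free involution $\tau\in[R_i]$. We
write it as $\tau y=\kappa(y)y$ with $\kappa(y)\in\Gamma_i\setminus\{1\}$.

\begin{lemma}\label{lem:pairing}
For every $q>0$ there is a pairing with $\nu_i(\kappa=\gamma)\leq q$ for all
$\gamma\in\Gamma_i$.
\end{lemma}

\begin{proof}
Write $Y_i=Z\times Z'$ as a product of two Bernoulli shifts with base $[0,1]$.
Generate the orbit relation on $Z$ by a free action of $V$, and fix a Borel
linear order on $Z$. Given $(z,z')$, let $gz$ be the least point of $V_Nz$.
Use the number $(gz')(1)$ to select $a\in V_N\setminus\{0\}$ uniformly, and
define $\kappa(z,z')$ by $\kappa(z,z')z=a\cdot z$. A point and its image
select the same $a$, so this is a pairing. Given $z$, the element $\kappa$ is
uniform on a set of size $2^N-1$. Take $N$ large.
\end{proof}

For $i=1,2$, fix any pairing $\tau_iy=\kappa_i(y)y$ such that
\begin{equation}\label{eq:atoms}
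 \nu_i(\kappa_i=\gamma)\leq\tfrac14\qquad(\gamma\in\Gamma_i).
\end{equation}
For $i\geq3$, put $\tau_i=\operatorname{id}$ and $\kappa_i=1$. Let $F_{i,0}$
be the orbit relation of $\tau_i$. The restriction of $R_i$ to a transversal
of $F_{i,0}$ is hyperfinite, so we can fix finite Borel equivalence relations
\[
 F_{i,0}\subseteq F_{i,1}\subseteq\cdots,\qquad\bigcup_nF_{i,n}=R_i.
\]
Fix also a Borel linear order on $Y_i$. The $F_{i,n}$-classes are called
\emph{$n$-tiles}, and the least point of a tile is its \emph{root}.

For $y\in Y_i$, let $D_n(y)=\{\gamma\in\Gamma_i:\gamma y\,F_{i,n}\,y\}$. The
\emph{$n$-type} $t_n(y)$ is the finite set $D_n(y)$, together with the
pullbacks under $\gamma\mapsto\gamma y$ of the order and of
$F_{i,0},\ldots,F_{i,n}$. There are countably many types, and we discard those
of measure zero. The type $t_n(y)$ determines $\kappa_i(y)$ and whether $y$ is
a root. It also determines $t_k(\gamma y)$ for all $k\leq n$ and
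$\gamma\in D_n(y)$. For $i\geq3$ the function $t_0$ is constant.

If $t_n(y)=t_n(y')$, we call the map $\gamma y\mapsto\gamma y'$,
$\gamma\in D_n(y)$, a \emph{translation} of the $n$-tile of $y$. It preserves
$k$-tiles and $k$-types for $k\leq n$. A \emph{random translation} of this
tile is obtained by drawing $y'$ from $\nu_i$ conditioned on $t_n(y')=t_n(y)$.
Its law does not depend on which point $y$ of the tile is used. This is
because each $\gamma\in D_n(y)$ maps $\{t_n=t_n(y)\}$ onto
$\{t_n=t_n(\gamma y)\}$ and preserves measure.

\subsection{The base}

We first choose the part of $E$ that will never move. By
Theorem~\ref{thm:MT}, write $E=E'*Q_3*Q_4*\cdots$, where each $Q_i$ is ergodic
hyperfinite and $E'$ is ergodic and treeable of cost $2$. Let $A$ have measure
$1/2$, and let $F\subseteq E'$ be a relation whose classes consist of one
point of $A$ and one point outside $A$. By \eqref{eq:compression} and
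Theorem~\ref{thm:MT}, we have $E'\res A=Q_0*Q_1*Q_2$, with factors that are
ergodic and hyperfinite on $A$. The relation $B=F\vee Q_0$ is ergodic and
hyperfinite on $X$, and Lemma~\ref{lem:freeprod}(a) gives
\begin{equation}\label{eq:decomposition}
 E=B*\freeprod_{i\in I}Q_i .
\end{equation}

Next we put labels on $B$. The Cayley graph of the infinite dihedral group is
a line whose edges have alternating colors $1$ and $2$. For each edge of color
$i$, draw $y$ from $\nu_i$, and write $t_0(y)$ at one end of the edge and
$t_0(\tau_iy)$ at the other. Give each vertex a uniform label in $[0,1]$, and
make all these choices independently. The dihedral group acts freely and
ergodically on the resulting probability space by moving the origin. By
Theorem~\ref{thm:dye} we may identify this space with $X$ in such a way that
the orbit relation is $B$.

Let $J_1,J_2\in[B]$ be the two generating involutions. The transformation
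$T=J_1J_2$ is a Bernoulli shift, so all its nonzero powers are ergodic. Let
$v(x)$ be the label of the vertex $x$. Let $b_i(x)$ be the type written at $x$
on the edge $\{x,J_ix\}$, and let $k_i(x)\in\Gamma_i$ be the value of
$\kappa_i$ that this type determines. For $i\geq3$, put
$J_i=\operatorname{id}$ and $k_i=1$, and let $b_i$ be the constant value of
$t_0$. The functions $b_i$, $i\in I$, are independent.

\subsection{Markings and twists}

\begin{definition}
A \emph{marking} is a family $\varphi=(\varphi_i)_{i\in I}$ of measure
isomorphisms $\varphi_i:Y_i\to X$ such that
\[
 E=\freeprod_{i\in I}\varphi_i(R_i),\qquad
 \varphi_i\tau_i=J_i\varphi_i,\qquad b_i\circ\varphi_i=t_0 .
\]
Its action $\alpha^\varphi$ is defined by
$\alpha^\varphi(\gamma)=\varphi_i\gamma\varphi_i^{-1}$ for
$\gamma\in\Gamma_i$.
\end{definition}

The action $\alpha^\varphi$ is free, generates $E$, and satisfies
\begin{equation}\label{eq:base}
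 \alpha^\varphi(k_i(x))x=J_ix .
\end{equation}

\begin{lemma}\label{lem:marking}
Markings exist.
\end{lemma}

\begin{proof}
For $i\geq3$, let $\varphi_i$ be an isomorphism of $R_i$ with $Q_i$. Let
$i\in\{1,2\}$. Let $A_i'\subseteq Y_i$ be the set of roots of $0$-tiles, and
let $A_i\subseteq X$ be the set where $b_i$ is the type of a root. Then $A_i$
is a transversal for $J_i$. By Lemma~\ref{lem:freeprod}(b), we may conjugate
$Q_i$ by an element of $[B]$ and assume that it lives on $A_i$.

The functions $t_0\res A_i'$ and $b_i\res A_i$ have the same distribution. By
Theorem~\ref{thm:dye} and ergodicity, some isomorphism $\varphi_i$ of
$R_i\res A_i'$ with $Q_i$ carries one to the other. Extend it by
$\varphi_i\tau_i=J_i\varphi_i$. Then $\varphi_i(R_i)=E_{J_i}*Q_i$. Since
$B=E_{J_1}*E_{J_2}$, the conclusion follows from \eqref{eq:decomposition}.
\end{proof}

Given a marking $\varphi$ and an index $i$, we use $\varphi_i$ to transport
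tiles, types, roots and translations to $X$. Put
\[
 G^\varphi_{i,n}=B\vee\varphi_i(F_{i,n}).
\]
These relations generate $E$, and $G^\varphi_{i,0}=B$.

\begin{definition}
A \emph{twist of level $k$} for $(\varphi,i)$ is an element
$\theta\in[G^\varphi_{i,k}]$ whose restriction to each $k$-tile is a
translation. To \emph{apply} the twist is to replace $\varphi_i$ by
$\theta\varphi_i$, leaving the other $\varphi_j$ unchanged.
\end{definition}

\begin{lemma}\label{lem:twist}
Let $\varphi'$ be obtained from a marking $\varphi$ by applying a twist
$\theta$ of level $k$ for $(\varphi,i)$. Then $\varphi'$ is a marking, and the
following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $G^{\varphi'}_{j,n}=G^\varphi_{j,n}$ for all $j$ and $n$.
\item For $n\leq k$, the $n$-tiles in $X$ are unchanged. If
$\gamma\in\Gamma_i$, and $x$ and $\alpha^\varphi(\gamma)x$ lie in one
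$k$-tile, then $\alpha^{\varphi'}(\gamma)x=\alpha^\varphi(\gamma)x$.
\item For $\gamma\in\Gamma_i$,
\[
 d_u\bigl(\alpha^{\varphi'}(\gamma),\alpha^\varphi(\gamma)\bigr)
 \leq\min\bigl\{\nu_i(\gamma\notin D_k),\ 2\mu(\supp\theta)\bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Translations preserve $n$-tiles and $n$-types for $n\leq k$, and commute with
the action inside a tile. This gives (b), and shows that $\theta$ preserves
$b_i$ and commutes with $J_i$. Part~(c) follows from (b) and the formula
$\alpha^{\varphi'}(\gamma)=\theta\alpha^\varphi(\gamma)\theta^{-1}$.

Let $F=\varphi_i(F_{i,k})$, let $Q$ be the restriction of $\varphi_i(R_i)$ to
the roots of $k$-tiles, and let $P=F*\freeprod_{j\neq i}\varphi_j(R_j)$. Then
$E=P*Q$. Both $J_1$ and $J_2$ lie in $[P]$, so $\theta\in[P]$ and
$E=P*\theta(Q)$. As $\theta(F)=F$, we have
$F*\theta(Q)=\varphi_i'(R_i)$. Hence $\varphi'$ is a marking.

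In (a), only the case $j=i$, $n>k$ remains. Both relations then contain
$G^\varphi_{i,k}$, and hence the graph of $\theta$. So they are equal.
\end{proof}

Apart from (c), this proof takes place inside each $E$-class and does not use
the measure. We will need this remark in Claim~\ref{clm:collision}.

\section{Actions with noise}

\subsection{Random fields}

Fix $i\in I$, $n\in\N$ and $\delta\in[0,1]$. We define a random family
$\xi=(\xi_\gamma)_{\gamma\in\Gamma_i}$ of points of $Y_i$. Draw $y$ from
$\nu_i$. Declare each $0$-tile in the orbit of $y$ to be \emph{loose} with
probability $\delta$, independently. Choose independent random translations,
one for each $n$-tile and one for each loose $0$-tile in this orbit. If
$\gamma y$ lies in a loose tile, let $\xi_\gamma$ be its image under the
translation of that tile. Otherwise let $\xi_\gamma$ be its image under the
translation of its $n$-tile. Denote the law of $\xi$ by $P^i_{n,\delta}$.

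Each $\xi_\gamma$ has law $\nu_i$, and $P^i_{n,\delta}$ is invariant under
right translation of the indices. Moreover $t_0(\xi_\gamma)=t_0(\gamma y)$. If
$i\geq3$ and $\delta=1$, the $\xi_\gamma$ are independent.

Say that two indices are in the same \emph{block} if the same translation is
used for both. Inside a block we have
$\xi_\gamma=\gamma\gamma'^{-1}\xi_{\gamma'}$. Given $y$ and the loose tiles,
different blocks are independent and each value has a nonatomic law. In
particular, values in different blocks almost surely lie in different orbits.
Note also that
\begin{equation}\label{eq:smallnoise}
 \PP(\xi_\gamma\neq\gamma\xi_1)\leq\nu_i(\gamma\notin D_n)+2\delta .
\end{equation}

To \emph{refresh} a family of points \emph{at level $k$ with probability
$\eta$} means the following. For each $k$-tile that meets the family,
independently and with probability $\eta$, apply one random translation of
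that tile to all the members lying in it.

\begin{lemma}\label{lem:refresh}
Let $\xi$ have law $P^i_{n,\delta}$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item Refreshing $\xi$ at level $k\leq n$ with probability $1$ gives the law
$P^i_{k,\delta}$.
\item Refreshing $\xi$ at level $0$ with probability $\eta$ gives the law
$P^i_{n,\,1-(1-\delta)(1-\eta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $y$ and the loose tiles. A translation followed by an independent
random translation of its image is a random translation of the original tile,
independent of the first map. In (b), each $0$-tile that was loose or is
refreshed thus ends up with its own independent random translation.

In (a), the non-loose parts of different $k$-tiles are sent into different
$k$-tiles, so after refreshing they are moved by independent random
translations of level $k$. The image of a loose tile lies in a $k$-tile that
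contains no other value. Each of its points is distributed as $\nu_i$
conditioned on a $0$-type. Refreshing preserves this distribution, because
$t_k$ refines $t_0$.
\end{proof}

A \emph{noise} is a family $p=(n_i,\delta_i)_{i\in I}$ with $n_i\in\N$,
$0<\delta_i\leq1$, and $\delta_i=1$ for all but finitely many $i$. Let $\cT$
be the tree whose vertices are the elements $h\in\Gamma$ and the cosets
$\Gamma_ih$, with $h$ adjacent to each $\Gamma_ih$. The \emph{entry} of a
coset is its element nearest to $1$ in $\cT$.

A marking $\varphi$ and a noise $p$ define a random \emph{field}
$(x_g)_{g\in\Gamma}$ with values in $X$. Draw $x_1$ from $\mu$ and move
outward in $\cT$. At a coset $\Gamma_ih$ with entry $h$, draw $\xi$ from
$P^i_{n_i,\delta_i}$ conditioned on $\varphi_i(\xi_1)=x_h$, and put
$x_{\gamma h}=\varphi_i(\xi_\gamma)$.

The law of the field is the relatively independent joining of the laws on the
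cosets over their shared coordinates. Hence it does not depend on the starting
vertex, and it is invariant under right translation. It has the Markov
property: given the value at an element, or all the values on a coset, the
branches of $\cT$ at that vertex are independent. For a pattern $c$, put
\[
 \Phi_{\varphi,p}(c)=\PP(x_{g_a}\in A_a\text{ for all }a).
\]

\subsection{Uniform decay of correlations}

An element of $\Gamma$ can be large because it has a large syllable or because
it has many syllables. We treat these cases in turn.

\begin{lemma}\label{lem:syllable}
Let $\xi$ have law $P^i_{n,\delta}$, let $m\geq1$ and let $\eps>0$. There is a
finite symmetric set $K_i\subseteq\Gamma_i$ containing $1$ with the following
property. If $U,U'\subseteq\Gamma_i$ have at most $m$ elements in total and
$U'U^{-1}\cap K_i=\varnothing$, then
\[
 \bigl|\operatorname{Cov}\bigl(f(\xi\res U),f'(\xi\res U')\bigr)\bigr|
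 \leq\eps
\]
for all measurable $f,f'$ with values in $[0,1]$.
\end{lemma}

\begin{proof}
Put $\eps'=\eps/3m$. Choose a finite set $W\ni1$, and a type-valued function
$t'$ on $Y_i$ depending only on the coordinates in $W$, such that
$\nu_i(t'\neq t_n)<\eps'$ and $\nu_i(D_n\not\subseteq W)<\eps'$. Let
$K_i=W^{-1}W$.

Outside an event of probability $m\eps'$, no $n$-tile meets both $Uy$ and
$U'y$, and then $\xi\res U$ and $\xi\res U'$ are independent given $y$. The
conditional expectation of $f(\xi\res U)$ given $y$ is a function of
$(t_n(uy))_{u\in U}$, and likewise for $f'$. If we replace $t_n$ by $t'$,
these two functions become independent, since $WU\cap WU'=\varnothing$. The
replacement changes the mean of their product by at most $m\eps'$, and the
product of their means by at most $m\eps'$.
\end{proof}

For $\gamma\in\Gamma_i\setminus\{1\}$, define a Markov operator on $L^2(X)$ by
$(M_\gamma f)(x)=\EE[f(x_\gamma)\mid x_1=x]$. A sequence of such elements is
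\emph{reduced} if consecutive terms lie in different factors. Below,
$\|\cdot\|$ is the $L^2$-norm.

\begin{lemma}\label{lem:long}
For every noise $p$ and every $\eps>0$ there is $L$ such that
\[
 \Bigl\|M_{\gamma_L}\cdots M_{\gamma_1}f-\int f\,d\mu\Bigr\|\leq\eps
\]
for all markings, all reduced sequences $\gamma_1,\ldots,\gamma_L$, and all
measurable $f:X\to[0,1]$.
\end{lemma}

\begin{proof}
Let $\delta=\min_i\delta_i>0$. Let $\Pi_i$ be the conditional expectation
given $b_i$, and put $H_i=(1-\delta_i)\operatorname{Id}+\delta_i\Pi_i$. Since
$\Pi_i$ is an orthogonal projection,
\[
 \|u\|^2-\|H_iu\|^2\geq\delta\|u-\Pi_iu\|^2
 \geq\delta\|H_iu-\Pi_iH_iu\|^2\qquad(u\in L^2(X)).
\]

For $\gamma\in\Gamma_i\setminus\{1\}$, let $C_\gamma=\{x:k_i(x)\neq\gamma\}$.
This set is $b_i$-measurable, and
$\mu(C_\gamma)=\mu(C_{\gamma^{-1}})\geq3/4$ by \eqref{eq:atoms}. If
$x_1\notin C_\gamma$, then $x_\gamma=J_ix_1\notin C_{\gamma^{-1}}$. Otherwise
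$x_\gamma\in C_{\gamma^{-1}}$, and $y$ and $\gamma y$ lie in different
$0$-tiles, which become loose independently. Therefore
\begin{equation}\label{eq:operator}
 M_\gamma f=1_{X\setminus C_\gamma}\,(f\circ J_i)
 +H_iM^0_\gamma H_i\bigl(1_{C_{\gamma^{-1}}}f\bigr).
\end{equation}
Here $M^0_\gamma$ is the Markov operator associated with $P^i_{n_i,0}$, and
the second summand is supported on $C_\gamma$. Applying the previous
inequality to both occurrences of $H_i$ gives
\begin{equation}\label{eq:loss}
 \|f\|^2-\|M_\gamma f\|^2\geq
 \delta\bigl\|1_{C_{\gamma^{-1}}}(f-\Pi_if)\bigr\|^2
 +\delta\bigl\|1_{C_\gamma}(M_\gamma f-\Pi_iM_\gamma f)\bigr\|^2 .
\end{equation}

Choose $\ell$ and then $\zeta>0$ such that $2^{-\ell}+9\ell\zeta\leq\eps$. Put
$L=(\ell+1)\lceil1/(\delta\zeta^2)\rceil$. Let $f_0=f$ and
$f_j=M_{\gamma_j}f_{j-1}$. The numbers $\|f_j\|^2$ decrease and lie in
$[0,1]$. So there are $\ell+1$ consecutive steps during which they decrease by
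at most $\delta\zeta^2$. Markov operators preserve integrals and do not
increase the distance to the mean. We may thus number these steps
$1,\ldots,\ell+1$, and it suffices to show that $f_\ell$ is within $\eps$ of a
constant.

Fix $1\leq j\leq\ell$, and let $\gamma_j\in\Gamma_i$ and
$\gamma_{j+1}\in\Gamma_{i'}$. Put $C=C_{\gamma_j}$ and
$C'=C_{\gamma_{j+1}^{-1}}$, and let $c_j$ be the mean of $f_j$ over $C'$. By
\eqref{eq:loss},
\[
 \|1_C(f_j-\Pi_if_j)\|\leq\zeta,\qquad
 \|1_{C'}(f_j-\Pi_{i'}f_j)\|\leq\zeta .
\]
Since $b_i$ and $b_{i'}$ are independent, Jensen's inequality gives
\[
 \mu(C')\,\|1_C(\Pi_if_j-c_j)\|^2
 \leq\|1_{C\cap C'}(\Pi_if_j-\Pi_{i'}f_j)\|^2\leq4\zeta^2 .
\]
It follows that
\begin{equation}\label{eq:constant}
 \|1_{C_{\gamma_j}}(f_j-c_j)\|\leq4\zeta .
\end{equation}
By \eqref{eq:operator}, the mean of $f_{j+1}$ over $C_{\gamma_{j+1}}$ is
$c_j$. Hence \eqref{eq:constant} also gives $|c_{j+1}-c_j|\leq5\zeta$ for
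$j<\ell$.

Given $x$, define $x^{(\ell)}=x$ and $x^{(j-1)}=J_ix^{(j)}$, where
$\gamma_j\in\Gamma_i$. Let $Z_j$ be the set of $x$ for which $j$ is the
largest index in $\{1,\ldots,\ell\}$ with $x^{(j)}\in C_{\gamma_j}$. Let $Z_0$
be the set where no such index exists. On $Z_j$, $j\geq1$, we have
$f_\ell(x)=f_j(x^{(j)})$ by \eqref{eq:operator}, so
$\|1_{Z_j}(f_\ell-c_j)\|\leq4\zeta$.

The set $Z_0$ is empty unless $\gamma_1,\ldots,\gamma_\ell$ alternate between
$\Gamma_1$ and $\Gamma_2$. In that case, membership in $Z_0$ prescribes the
group elements on $\ell$ distinct edges of the base line. These are
independent, so $\mu(Z_0)\leq4^{-\ell}$. Altogether
\[
 \|f_\ell-c_\ell\|\leq4\ell\zeta+5\ell\zeta+2^{-\ell}\leq\eps.\qedhere
\]
\end{proof}

Call a pattern \emph{$K$-bounded} if $g_ag_b^{-1}\in K$ for all $a,b$.

\begin{proposition}\label{prop:decay}
Let $p,p'$ be noises, let $m\geq1$ and let $\eps>0$. There is a finite
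$K\subseteq\Gamma$ such that every pattern $c$ of size at most $m$ can be
partitioned into $K$-bounded subpatterns $c_1,\ldots,c_l$ with
\[
 \Bigl|\Phi(c)-\prod_{j=1}^l\Phi(c_j)\Bigr|\leq\eps
\]
for every marking $\varphi$ and for both $\Phi=\Phi_{\varphi,p}$ and
$\Phi=\Phi_{\varphi,p'}$.
\end{proposition}

\begin{proof}
Choose $L$ and sets $K_i$ as in Lemmas~\ref{lem:long} and~\ref{lem:syllable},
with error $\eps/m$, that work for both noises. For all but finitely many $i$
the values on a coset are independent, and we take $K_i=\{1\}$. Thus
\[
 K=\Bigl(\bigcup_iK_i^m\Bigr)^{(2m+1)L}
\]
is finite. It suffices to split a pattern that is not $K$-bounded into two
nonempty parts with error at most $\eps/m$, since we can then iterate.

Let $\cS$ be the subtree of $\cT$ spanned by the elements $g_a$. Its leaves
are among the $g_a$. So all its degrees are at most $m$, and it has at most
$2m$ \emph{special} vertices, by which we mean branch vertices and the $g_a$.

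Suppose first that $\cS$ contains a path between two group elements $h,h'$
that passes through $L$ cosets and has no special vertex in its interior. This
path separates the pattern into two nonempty parts. Let $f(x_h)$ and
$f'(x_{h'})$ be their conditional probabilities given $x_h$ and $x_{h'}$,
respectively. By the Markov property,
$\Phi(c)=\int f\cdot M_{\gamma_L}\cdots M_{\gamma_1}f'\,d\mu$ for a reduced
sequence $(\gamma_j)$. Lemma~\ref{lem:long} gives the required splitting.

Suppose next that the neighbors in $\cS$ of some coset $\Gamma_ih\in\cS$ can
be partitioned into nonempty sets $Uh$ and $U'h$ with
$U'U^{-1}\cap K_i=\varnothing$. The branches through these two sets separate
the pattern into two nonempty parts. Condition on the values on the coset and
apply Lemma~\ref{lem:syllable}.

If neither case occurs, the path between any $g_a$ and $g_b$ passes through
fewer than $(2m+1)L$ cosets, and every syllable of $g_ag_b^{-1}$ lies in some
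$K_i^m$. The pattern is then $K$-bounded.
\end{proof}

\subsection{Replacing noise by a twist}

\begin{proposition}\label{prop:replace}
Let $\varphi$ be a marking and let $p$ be a noise. Let $p'$ be a noise
obtained from $p$ by one of the following changes at a single index $i$:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item increasing $n_i$ to $n_i'$;
\item decreasing $\delta_i$ to $\delta_i'$.
\end{enumerate}
Given finitely many patterns and $\eps>0$, there is a twist $\theta$ for
$(\varphi,i)$ such that the resulting marking $\varphi'$ satisfies
\[
 |\Phi_{\varphi',p'}(c)-\Phi_{\varphi,p}(c)|<\eps
\]
for each of these patterns $c$. In case~\textup{(a)} the twist has level
$n_i$. In case~\textup{(b)} it has level $0$, and
$\mu(\supp\theta)\leq2\delta_i$.
\end{proposition}

\begin{proof}
In case~(a), put $k=n_i$ and $\eta=1$. In case~(b), put $k=0$ and define
$\eta$ by $1-\delta_i=(1-\delta_i')(1-\eta)$, so that $0<\eta\leq\delta_i$.
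Write $\alpha=\alpha^\varphi$, and identify $Y_i$ with $X$ by $\varphi_i$. In
this proof, tiles and types have level $k$ and belong to the $i$th factor. Let
$P$ and $P'$ be the laws that $p$ and $p'$ assign to this factor. By
Lemma~\ref{lem:refresh}, refreshing $P'$ at level $k$ with probability $\eta$
gives $P$.

Let $\cS$ be the finite subtree of $\cT$ spanned by $1$ and all the group
elements in the given patterns. Choose $d$ such that $2d>|g'g^{-1}|+2$ for all
group elements $g,g'\in\cS$.

\emph{The flips.} Consider the set of roots of one given type. The restriction
of $E_{T^d}$ to this set is ergodic and hyperfinite, so it is generated by a
free action of $V$. Do this for each type of root, and extend the actions from
roots to tiles by translations. We obtain a p.m.p. action of $V$ on $X$ by
twists of level $k$, which is ergodic on each level set of $t_k$. Discard an
$E$-invariant null set so that the identities defining $\varphi$ and this
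action hold at every point.

Fix $N$ for the moment. Let $\pi(x)$ be the least point in the $V_N$-orbit of
the root of the tile of $x$. For $\lambda:X\to V_N$, put
\[
 \theta_\lambda(x)=\lambda(\pi(x))\cdot x .
\]
As $\pi$ is constant on tiles and on $V_N$-orbits, $\theta_\lambda$ is an
involution that translates each tile. If $\lambda$ is Borel, it is a twist of
level $k$. Let $\varphi^\lambda$ be the resulting marking and $\alpha^\lambda$
its action.

The field of $(\varphi^\lambda,p')$ on $\cS$ is produced by the following
procedure. Draw $x_1$ from $\mu$. Treat cosets of $\Gamma_j$, $j\neq i$, as
for $(\varphi,p)$. At a coset $\Gamma_ih$ with entry $h$, draw $z$ from $P'$
conditioned on $z_1=\theta_\lambda(x_h)$, and put
$x_{\gamma h}=\theta_\lambda(z_\gamma)$ for $\gamma h\in\cS$.

This procedure queries $\lambda$ at boundedly many points. Let $\rho$ be the
law of an element of $V_N$ that is chosen uniformly with probability $\eta$
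and is $0$ otherwise. In an \emph{ideal run} of the procedure, the value of
$\lambda$ at a point is drawn independently from $\rho$ when that point is
first queried, and is remembered afterwards. Let $\Phi_N(c)$ be the
probability of the pattern $c$ in an ideal run.

At any coset, the conditional draw can be made in two steps. First draw $y$
and the loose tiles, which determine the blocks. The block of the entry is
then filled in by the action. In each other block one \emph{fresh} value is
drawn from a nonatomic law, and the rest is filled in by the action. Almost
surely, each fresh value lies in an $E$-class that the run has not met before.
All other steps stay inside an $E$-class.

\begin{claim}\label{clm:collision}
Almost surely in an ideal run, if $g,g'\in\cS$ and $\pi(x_g)=\pi(x_{g'})$,
then $x_g$ and $x_{g'}$ lie in one tile and $\Gamma_ig=\Gamma_ig'$.
\end{claim}

\begin{proof}[Proof of the claim]
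Extend the queried values of $\lambda$ by $0$. By the remark after
Lemma~\ref{lem:twist}, at every point the action $\alpha^\lambda$ is free,
satisfies \eqref{eq:base}, and agrees with $\alpha$ inside tiles.

The points $x_g$ and $x_{g'}$ are $E$-equivalent. So the path from $g$ to $g'$
crosses each coset inside a single block, and
$x_{g'}=\alpha^\lambda(g'g^{-1})x_g$. The roots $u,u'$ of their tiles
therefore satisfy $u'=\alpha^\lambda(w)u$ with $|w|\leq|g'g^{-1}|+2<2d$. On
the other hand $u'\in V_Nu$, so $u'=T^{dj}u$ for some $j\in\Z$. By
\eqref{eq:base} and freeness, $|w|=2d|j|$. Hence $j=0$ and $u=u'$. Freeness
now gives $g'g^{-1}\in\Gamma_i$.
\end{proof}

\begin{claim}\label{clm:limit}
$\Phi_N(c)\to\Phi_{\varphi,p}(c)$ as $N\to\infty$, for each given pattern $c$.
\end{claim}

\begin{proof}[Proof of the claim]
By Claim~\ref{clm:collision}, an ideal run has the same law as a run in which
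every coset of $\Gamma_i$ uses new independent flips, one for each tile met by
its values. We can thus compute $\Phi_N(c)$ recursively from the leaves of
$\cS$. At a coset of $\Gamma_i$, the recursion applies an operation of the
form
\[
 \Psi_N\bigl((f_\gamma)_{\gamma\in U}\bigr)(x)
 =\EE\Bigl[\prod_{\gamma\in U}f_\gamma(x_{\gamma h})\Bigm|x_h=x\Bigr],
\]
where $U\subseteq\Gamma_i\setminus\{1\}$ is finite and $f_\gamma:X\to[0,1]$.
All other operations are the same as for $(\varphi,p)$. Each operation is
$1$-Lipschitz for the $L^1$-norm in each argument. So it suffices to prove
that, for fixed arguments, $\Psi_N$ converges in $L^1$ to the operation given
by $P$.

Let $z$ have law $P'$. For a partition $\cU$ of $U\cup\{1\}$, let
$\Omega_\cU$ be the event that the points $z_\gamma$ are grouped into tiles
according to $\cU$. Pick $\gamma_C$ in each part $C$, taking
$\gamma_{C_0}=1$ for the part $C_0$ that contains $1$. Put
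\[
 f_C=\prod_{\gamma\in C\setminus\{1\}}
 f_\gamma\circ\alpha(\gamma\gamma_C^{-1}),\qquad
 (S_Nf)(x)=\sum_{a\in V_N}\rho(a)f(a\cdot x).
\]
Values in one tile belong to one block, and flips commute with the action
inside a tile. Hence
\[
 \Psi_N\bigl((f_\gamma)\bigr)=\sum_{\cU}f_{C_0}\cdot
 S_N\Bigl(\EE\Bigl[1_{\Omega_\cU}\prod_{C\neq C_0}(S_Nf_C)(z_{\gamma_C})
 \Bigm|z_1=\cdot\,\Bigr]\Bigr).
\]
By the reverse martingale theorem, the Markov operators $S_N$ converge
strongly to the self-adjoint operator
$S=(1-\eta)\operatorname{Id}+\eta\,\EE[\,\cdot\mid t_k]$. So this finite sum
converges in $L^1$ to the same expression with $S$ in place of $S_N$. That
expression is the operation for the law obtained by refreshing $P'$ at level
$k$ with probability $\eta$, and this law is $P$.
\end{proof}

\emph{A Borel choice of flips.} Fix $N$ such that
$|\Phi_N(c)-\Phi_{\varphi,p}(c)|<\eps/2$ for the given patterns. Take a
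refining sequence of finite Borel partitions of $X$ that separates points. Let
$\lambda_s$ be a random function that is constant on the cells of the $s$th
partition, with independent values of law $\rho$.

Run the procedure twice, independently except that both runs use the same
$\lambda_s$. We can couple these runs with two independent ideal runs so that
they agree unless one of two events occurs. The first is that two distinct
points queried in the ideal runs lie in one cell. Its probability tends to $0$
as $s\to\infty$. The second is that some point is queried in both ideal runs.
It has probability $0$, since an ideal run almost surely avoids any given
$E$-class. Therefore
\[
 \EE\,\Phi_{\varphi^{\lambda_s},p'}(c)\longrightarrow\Phi_N(c),\qquad
 \EE\,\Phi_{\varphi^{\lambda_s},p'}(c)^2\longrightarrow\Phi_N(c)^2 .
\]
By Chebyshev's inequality, for large $s$, with probability greater than $1/2$
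we have $|\Phi_{\varphi^{\lambda_s},p'}(c)-\Phi_N(c)|<\eps/2$ for all the
given patterns. Also $\EE\,\mu(\supp\theta_{\lambda_s})\leq\eta$, so
$\mu(\supp\theta_{\lambda_s})\leq2\eta$ with probability at least $1/2$. Any
$\lambda_s$ with both properties gives the required twist.
\end{proof}

\section{Treeable relations are generated by mixing actions}

Together with Lemma~\ref{lem:marking}, the following theorem proves
Theorem~\ref{thm:main}(i), and hence Theorem~\ref{thm:free}.

\begin{theorem}\label{thm:near}
Let $\varphi$ be a marking, let $W\subseteq\bigcup_i\Gamma_i$ be finite, and
let $0<\eps<1$. There is a free action $\beta$ of $\Gamma$, mixing of all
orders, such that $E_\beta=E$ and
$d_u(\beta(\gamma),\alpha^\varphi(\gamma))\leq\eps$ for all $\gamma\in W$.
\end{theorem}

\begin{proof}
Choose $i_0\geq2$ with $W\subseteq\bigcup_{i\leq i_0}\Gamma_i$. For $s\geq1$
define a noise $p^s=(n_i^s,\delta_i^s)_{i\in I}$ as follows. If $i>i_0+s$, put
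$(n_i^s,\delta_i^s)=(0,1)$. If $i\leq i_0+s$, put
$\delta_i^s=\eps2^{-s-3}$, and choose $n_i^s\geq s$, increasing in $s$, so
large that
\[
 e_s(\gamma):=\nu_i(\gamma\notin D_{n_i^s})+4\delta_i^s\leq\eps2^{-s}
\]
for $\gamma\in W\cap\Gamma_i$ and for the first $s$ elements $\gamma$ in a
fixed enumeration of $\Gamma_i$. Define $e_s(\gamma)$ by the same formula for
all $i$ and all $\gamma\in\Gamma_i\setminus\{1\}$. Then $\sum_se_s(\gamma)$ is
finite for every such $\gamma$, and it is at most $\eps$ for $\gamma\in W$.

Let $\mathcal A_1\subseteq\mathcal A_2\subseteq\cdots$ be finite families of
Borel sets whose union is dense in the measure algebra. An \emph{$s$-pattern}
is a pattern of size at most $s$ whose sets belong to $\mathcal A_s$. We
construct markings $\varphi^s$, with $\varphi^1=\varphi$, such that
$\Phi_s=\Phi_{\varphi^s,p^s}$ satisfies
\begin{equation}\label{eq:cauchy}
 |\Phi_{s+1}(c)-\Phi_s(c)|\leq3\cdot2^{-s}
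 \qquad\text{for every $s$-pattern }c.
\end{equation}

Suppose that $\varphi^s$ is given. Let $K$ be given by
Proposition~\ref{prop:decay} for the noises $p^s,p^{s+1}$, with size $s$ and
error $2^{-s}$. This set does not depend on the marking that we are about to
choose. Up to right translation there are finitely many $K$-bounded
$s$-patterns. By finitely many applications of Proposition~\ref{prop:replace},
we find $\varphi^{s+1}$ such that $\Phi_{s+1}$ and $\Phi_s$ differ by at most
$2^{-s}/s$ on each of them. Now split an arbitrary $s$-pattern into at most
$s$ subpatterns as in Proposition~\ref{prop:decay}. The two products differ by
at most $2^{-s}$, which gives \eqref{eq:cauchy}.

In this step the $i$th factor undergoes at most one twist of level $n_i^s$,
followed by one twist $\sigma_{i,s}\in[B]$ of level $0$, possibly trivial,
with $\mu(\supp\sigma_{i,s})\leq2\delta_i^s$. Write
$\alpha_s=\alpha^{\varphi^s}$. By Lemma~\ref{lem:twist}(c),
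\[
 d_u(\alpha_{s+1}(\gamma),\alpha_s(\gamma))\leq e_s(\gamma)
 \qquad(\gamma\in\Gamma_i\setminus\{1\}).
\]
Hence $\beta(g)=\lim_s\alpha_s(g)$ exists in $[E]$ for every $g\in\Gamma$.
This defines an action $\beta$ with the required bound on $W$. It is free,
because a $d_u$-limit of transformations without fixed points has no fixed
points.

\begin{claim}
$E_\beta=E$.
\end{claim}

\begin{proof}[Proof of the claim]
Equation \eqref{eq:base} holds for every $\alpha_s$, and so for $\beta$. Thus
$B\subseteq E_\beta$.

Fix $i$ and $n$, and choose $s_0$ with $n_i^{s_0}\geq n$. Let
$F=\varphi_i^{s_0}(F_{i,n})$, and for $s>s_0$ put
$\sigma^s=\sigma_{i,s-1}\cdots\sigma_{i,s_0}\in[B]$. By
Lemma~\ref{lem:twist}(b), twists of level at least $n$ change neither the
$n$-tiles nor the action inside them. The twists $\sigma_{i,s}$ conjugate
both. So if $\gamma\in\Gamma_i$ and $x'=\alpha_{s_0}(\gamma)x$ is
$F$-equivalent to $x$, then
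\[
 \alpha_s(\gamma)\sigma^sx=\sigma^sx'\qquad(s>s_0).
\]
The measures of the supports of the $\sigma_{i,s}$ are summable in $s$, so
$\sigma^s$ converges to some $\sigma\in[B]$. In the limit,
$\beta(\gamma)\sigma x=\sigma x'$. Since $B\subseteq E_\beta$, this gives
$F\subseteq E_\beta$. By Lemma~\ref{lem:twist}(a),
$G^\varphi_{i,n}=B\vee F\subseteq E_\beta$. These relations generate $E$.
\end{proof}

It remains to prove mixing. Consider the field of $(\varphi^s,p^s)$. By
\eqref{eq:smallnoise}, for $\gamma\in\Gamma_i\setminus\{1\}$ and
$h\in\Gamma$,
\[
 \PP\bigl(x_{\gamma h}\neq\beta(\gamma)x_h\bigr)
 \leq e_s(\gamma)+d_u(\alpha_s(\gamma),\beta(\gamma))\longrightarrow0 .
\]
Hence $\PP(x_g\neq\beta(g)x_1)\to0$ for every $g\in\Gamma$, and so
$\Phi_s(c)\to\Phi_\beta(c)$ for every pattern $c$. Summing \eqref{eq:cauchy},
we get
\[
 |\Phi_\beta(c)-\Phi_s(c)|\leq6\cdot2^{-s}
 \qquad\text{for every $s$-pattern }c.
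\]
Let $K$ be the set used at step $s$, and let $c$ be an $s$-pattern with
$g_ag_b^{-1}\notin K$ for all $a\neq b$. Its $K$-bounded subpatterns have size
one. Therefore
\[
 \Bigl|\Phi_\beta(c)-\prod_a\mu(A_a)\Bigr|\leq7\cdot2^{-s}.
\]
As $s$ is arbitrary and $\bigcup_s\mathcal A_s$ is dense, $\beta$ is mixing of
all orders.
\end{proof}

\begin{corollary}
Every non-hyperfinite ergodic treeable p.m.p. CBER has a restriction to a set
of positive measure that is generated by a free action of a nonabelian free
group which is mixing of all orders.
\end{corollary}

\begin{proof}
Such a relation has cost greater than $1$ \cite{Gaboriau}. By
\eqref{eq:compression}, some restriction has cost in $\{2,3,\ldots,\infty\}$.
Apply Theorem~\ref{thm:main}(i).
\end{proof}

\section{Weak density of mixing actions in an orbit equivalence class}

The pairings and the orders in Section~\ref{sec:tiles} were arbitrary, subject
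to \eqref{eq:atoms}. We now choose them so that some marking approximates a
prescribed action. Distances between laws are measured in total variation.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\omega\in A(\Gamma,X,\mu)$. Let $f$ be a Borel map from $X$ to a finite
set, let $W\subseteq\bigcup_{i\leq i_0}\Gamma_i$ be finite, where $i_0\in I$
and $i_0\geq2$, and let $0<\eps<1$. We will find a free action $\beta$, mixing
of all orders and with $E_\beta=E$, and a map $f'$ with the same law as $f$,
such that the laws of
\[
 (f',f'\circ\beta(\gamma))\quad\text{and}\quad(f,f\circ\omega(\gamma))
\]
are within $6\eps$ for all $\gamma\in W$. This suffices. Indeed, we can
conjugate $\beta$ by an automorphism that carries $f'$ to $f$, and conditions
of this form give a neighborhood base at $\omega$ because the $\Gamma_i$
generate $\Gamma$.

For $i\leq i_0$, write $Y_i=Y_i'\times Y_i''$ as a product of two Bernoulli
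shifts with nonatomic base. By Theorem~\ref{thm:conjugacy}, there is a map
$f_i$ on $Y_i''$, with the same law as $f$, such that the law of
$(f_i,f_i\circ\gamma)$ is within $\eps$ of that of
$(f,f\circ\omega(\gamma))$ for $\gamma\in W\cap\Gamma_i$. Regard $f_i$ as a
map on $Y_i$.

For $i=1,2$, apply Lemma~\ref{lem:pairing} to $Y_i'$ with a small $q\leq1/4$,
and use the resulting function $\kappa_i$ to define the pairing of $Y_i$.
Order $Y_i$ lexicographically, comparing the $Y_i'$-coordinates first. Then
$t_0$ depends only on the $Y_i'$-coordinate. Since $Y_i''$ is mixing, the law
of $(f_i,f_i\circ\gamma)$ is within $\eps/2$ of the product of its marginals
for all but finitely many $\gamma$. So for small enough $q$, the law of
\[
 (t_0,\ f_i,\ f_i\circ\tau_i)
\]
is within $\eps$ of the product of its three marginals.

Construct the base from these data, and take any marking $\varphi$. Let $f'$
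be a function of the vertex label $v$ that has the same law as $f$. For
$i=1,2$, the functions $b_i$, $f'$ and $f'\circ J_i$ are independent. Hence
the laws of
\[
 (b_i,\ f_i\circ\varphi_i^{-1},\ f_i\circ\varphi_i^{-1}\circ J_i)
 \quad\text{and}\quad(b_i,\ f',\ f'\circ J_i)
\]
are within $\eps$. Let $A_i$ be the set of roots of $0$-tiles. As $B$ is
ergodic, some element of $[B\res A_i]$ preserves $b_i$ and carries the first
triple to the second outside a set of measure at most $\eps$. Extend it to $X$
so that it commutes with $J_i$. This is a twist of level $0$, and after
applying it we have
\[
 \nu_i(f'\circ\varphi_i\neq f_i)\leq2\eps .
\]
For $3\leq i\leq i_0$, every element of $[B]$ is a twist of level $0$, so we
can arrange that $f'\circ\varphi_i=f_i$.

For the resulting marking $\varphi$ and for $\gamma\in W$, the law of
$(f',f'\circ\alpha^\varphi(\gamma))$ is within $5\eps$ of that of
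$(f,f\circ\omega(\gamma))$. Theorem~\ref{thm:near} now provides $\beta$.
\end{proof}

Our construction uses the free product decomposition of the group as well as
the treeability of the relation. All free p.m.p. actions of surface groups are
treeable \cite{CGMTD}, but these groups are not covered by
Theorem~\ref{thm:main}. For $\Z$, Dye's theorem also gives more than mixing,
since the new generator can be a Bernoulli shift. This suggests two questions.

\begin{question}
Is every free ergodic p.m.p. action of a closed hyperbolic surface group orbit
equivalent to a mixing action of the same group?
\end{question}

\begin{question}
Is every free ergodic p.m.p. action of $\F_2$ orbit equivalent to an action of
$\F_2$ in which every nontrivial element is a Bernoulli transformation?
\end{question}

\end{document}
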